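\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\op{\operatorname}
\newcommand\End{\op{End}}
\newcommand\Ext{\op{Ext}}
\newcommand\GL{\op{GL}}
\newcommand\Hilb{\op{-Hilb}}
\newcommand\Hom{\op{Hom}}
\newcommand\rank{\op{rank}}
\newcommand\Rep{\op{Rep}}
\newcommand\SL{\op{SL}}
\newcommand\Spec{\op{Spec}}
\newcommand\tr{\op{tr}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
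\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}

\begin{document}
\title[Moduli of $G$-constellations]
{Resolution of quotient threefold singularities by moduli of $G$-constellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite subgroup of $\GL(3,\bC)$.
If $G\subset\SL(3,\bC)$ and $\theta$ is generic, then the moduli space
$\cM_\theta$ of $\theta$-stable $G$-constellations is a resolution of
$\bA^3/G$ by \cite{BKR01}. For other groups it can be singular or reducible.
We prove that every $G$ admits a generic $\theta$ for which the whole scheme
$\cM_\theta$ is smooth and irreducible, and is a resolution of $\bA^3/G$.
We also prove Jung's conjecture that the economic resolution of a terminal
quotient singularity is the whole of $\cM_\theta$ for a suitable $\theta$.
\end{abstract}
\maketitle

\section{Introduction.}
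Let $G$ be a finite subgroup of $\GL(3,\bC)$, acting on
$U=\bA^3=\Spec S$, and let $X=U/G=\Spec R$.
A $G$-constellation is a $G$-equivariant coherent sheaf $M$ on $U$ whose
space of sections is the regular representation $\bC[G]$.
Let $\theta$ be a real linear form on the representation ring of $G$ with
$\theta(\bC[G])=0$. Then $M$ is $\theta$-stable (resp.\ $\theta$-semistable)
if $\theta(M')>0$ (resp.\ $\theta(M')\geq0$) for every non-zero proper
$G$-subsheaf $M'$, and $\theta$ is generic if the two notions agree.
For generic rational $\theta$, the $\theta$-stable $G$-constellations have
a fine moduli scheme $\cM_\theta$ by \cite{King94} and \cite{CI04}.
The $G$-orbit Hilbert scheme $G\Hilb(U)$ is one of these schemes.

If $G\subset\SL(3,\bC)$, then every such $\cM_\theta$ is a crepant resolution of
$X$ by \cite{BKR01} and \cite{CI04}, and every projective crepant resolution
arises in this way by \cite{CI04} and \cite{Yamagishi}.
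In dimension two, $\cM_\theta$ is a resolution for every finite subgroup of
$\GL(2,\bC)$ by \cite{Ishii02} and \cite{Ishii20}.
For subgroups of $\GL(3,\bC)$, however, $G\Hilb(U)$ can be singular
\cite{Ked11} or reducible \cite{CMT07}. This leaves the problem
whether some other $\cM_\theta$ resolves $X$. Our main result solves it.

\begin{thm}\label{thm:main}
For every finite subgroup $G$ of $\GL(3,\bC)$, there is a generic $\theta$
such that the scheme $\cM_\theta$ is smooth and irreducible, and the natural
morphism $\cM_\theta\to X$ is a projective resolution of singularities,
which is an isomorphism over the smooth locus of $X$.
\end{thm}

The earlier results outside $\SL(3,\bC)$ that we know of treat particular
abelian groups, and mostly concern only the birational component $Y_\theta$
of $\cM_\theta$. For the terminal singularity $\frac1r(1,a,r-a)$,
K\k{e}dzierski \cite{Ked14} found $\theta$ such that the normalization of
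$Y_\theta$ is the economic resolution. Jung \cite{Jung16} proved that
$Y_\theta$ itself is this resolution and is a connected component of
$\cM_\theta$. He conjectured that $\cM_\theta$ is irreducible, and proved this for $a=2$ in
\cite{JungThesis}. See also \cite{Jung18} for some abelian groups with
smooth minimal models, and \cite{Kaijima} for the birational component of
$G\Hilb(U)$ when $X$ is a canonical abelian quotient.
The proof of Theorem~\ref{thm:main} needs Jung's conjecture, which is
our second result.

\begin{thm}\label{thm:jung}
Let $G$ be of type $\frac1r(1,a,r-a)$ with $\gcd(r,a)=1$, and let $\theta$ be
admissible in the sense of Definition~\ref{defn:admissible}. Then $\theta$ is
generic, and the scheme $\cM_\theta$ is the economic resolution of $X$.
\end{thm}

See Theorem~\ref{thm:terminal}. The admissible parameters are built by the
recursion used in \cite{Ked14} and \cite{Jung16}.

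We work with the derived categories of a sequence of orbifolds,
which starts from $[U/G]$ and ends with an orbifold with terminal singularities.
Sequences of this kind, and the fully faithful functors between
their derived categories, are due to Kawamata \cite{Kawamata05},
\cite{Kawamata18}. What we add is a stability parameter for each functor,
for which \emph{every} semistable constellation lies in the essential image.
For a weighted blow-up we obtain it by separating the characters into special
and non-special ones, as is done for surfaces in \cite{Ishii02} and \cite{IN16}.
Parameters of different orders of magnitude are then superposed as in
\cite{IIN13}, \cite{Ked14} and \cite{Ishii20}.

The article is arranged as follows.
In Section~\ref{sec:orbifolds}, we define constellations on an orbifold, and
explain how to pass from one orbifold to another.
In Section~\ref{sec:normal}, we reduce the problem to orbifolds with abelian stabilizers.
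In Section~\ref{sec:blowup}, we study the weighted blow-up defined by an
element of age at most one.
In Section~\ref{sec:terminal}, which is independent of the preceding sections,
we prove Theorem~\ref{thm:jung}.
In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main}.
In the last section we compute $\theta$ for the groups
$\frac1{14}(1,9,11)$ and $\frac17(1,2,3)$.

\section{Constellations on orbifolds}\label{sec:orbifolds}

\subsection{Orbifolds and parameters}
\begin{defn}
An \emph{orbifold} is a separated Deligne--Mumford stack $\cX=[W/T]$ of
dimension three with trivial generic stabilizer, together with a birational
morphism to $X$, such that one of the following holds:
\begin{enumerate}
\item[(i)] $T$ is a finite group acting linearly on $W=\bA^3$,
\item[(ii)] $T$ is a diagonalizable group, and $W$ is a smooth irreducible
quasi-projective variety.
\end{enumerate}
In the case (ii) we call $\cX$ \emph{diagonal}.
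\end{defn}

Let $D(\cX)$ be the bounded derived category of coherent sheaves, $K(\cX)$
its Grothendieck group, and $\cA(\cX)$ the category of coherent sheaves with
zero-dimensional support. Let $G_x$ be the stabilizer of a closed point $x$.
A sheaf $F$ supported at $x$ is a $G_x$-equivariant
$\bC[[x_1,x_2,x_3]]$-module of finite length, where $G_x$ acts linearly and faithfully
on the variables. If $E_x$ denotes the derived fiber of $E\in K(\cX)$, then
\begin{equation}\label{eq:euler}
\chi(E,F):=\sum_i(-1)^i\dim\Ext^i(E,F)
=\frac1{|G_x|}\sum_{h\in G_x}\tr(h^{-1}|E_x)\tr(h|F).
\end{equation}

\begin{defn}
A \emph{parameter} on $\cX$ is a function $\theta=\chi(E,-)$ on $\cA(\cX)$,
where $E\in K(\cX)\otimes\bR$ has rank zero.
A \emph{constellation} on $\cX$ is a sheaf $F\in\cA(\cX)$ such that
$$\End(F)=\bC,\qquad \chi(E,F)=\rank E\quad\text{for all }E\in K(\cX).$$
It is \emph{$\theta$-semistable} if $\theta(F')\geq0$ for every subsheaf $F'$.
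\end{defn}

\begin{lemma}\label{lemma:basic}
The following hold.
\begin{enumerate}
\item On $[U/G]$, the parameters are those of the introduction, and the
constellations are the $G$-constellations with only scalar endomorphisms.
\item A constellation on a diagonal orbifold is supported at a single point
$x$, and is the regular representation of $G_x$.
\item A parameter takes only finitely many values on the subsheaves of
constellations.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $K([U/G])$ is the representation ring of $G$. This proves (1), and
also (3) for linear quotients. Let $\cX=[W/T]$ be diagonal.
A constellation $F$ is indecomposable, so its support is a point $x$.
Every character of $G_x$ extends to $T$, hence is the fiber of a line bundle.
Thus it occurs in $F$ exactly once. This proves (2).
Only finitely many $h\in T$ have a fixed point, and $\tr(h|E_x)$ is locally
constant on $W^h$. Hence (3) follows from (2) and \eqref{eq:euler}.
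\end{proof}

Let $F$ be a constellation. Since $\End(F)=\bC$, its deformation functor is
pro-represented by a complete local ring $O_F^{\rm def}$. The ring $R$ acts on
the universal deformation by scalars, which gives a homomorphism
$R\to O_F^{\rm def}$.

\begin{defn}
A parameter $\theta$ on $\cX$ is \emph{resolving} if, for every
$\theta$-semistable constellation $F$, the ring $O_F^{\rm def}$ is regular of
dimension three and $R\to O_F^{\rm def}$ is injective.
\end{defn}

\begin{lemma}\label{lemma:resolving}
Let $\theta$ be a resolving parameter on $[U/G]$. Then for every generic rational
$\tilde\theta$ sufficiently close to $\theta$, the scheme $\cM_{\tilde\theta}$
is smooth and irreducible, and it is projective and birational over $X$.
\end{lemma}
\begin{proof}
There are finitely many classes of subrepresentations of $\bC[G]$. Hence a
$\tilde\theta$-stable $G$-constellation $M$ is $\theta$-semistable. It has only
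scalar endomorphisms, and $O_M^{\rm def}$ is the complete local ring of
$\cM_{\tilde\theta}$ at $M$. The action of $R$ on the universal family
defines $f:\cM_{\tilde\theta}\to X$. By the assumption,
$\cM_{\tilde\theta}$ is smooth and each of its components dominates $X$.
A free orbit supports exactly one $G$-constellation, which is stable.
Hence $f$ is bijective over a dense open subset of $X$, so that
$\cM_{\tilde\theta}$ is irreducible and $f$ is birational.

By the construction in \cite{King94}, $\cM_{\tilde\theta}$ is projective over an
affine scheme whose coordinate ring is generated by traces of elements of
the skew group algebra $S\#G$. As functions on $\cM_{\tilde\theta}$, these
traces are integral over $R$, because $S\#G$ is finite over $R$.
Hence $f$ is projective.
\end{proof}

Generic rational parameters are dense, because the class of $\bC[G]$ is indivisible.

\subsection{Reductions}
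\begin{defn}\label{defn:reduction}
A \emph{reduction} of an orbifold $\cX$ to an orbifold $\cX'$ consists of an
$R$-linear triangulated functor $\Phi:D(\cX')\to D(\cX)$ and a parameter
$\theta_0$ on $\cX$ such that
\begin{enumerate}
\item[(a)] $\Phi$ is fully faithful, preserves ranks, and sends $\cA(\cX')$
into $\cA(\cX)$,
\item[(b)] $\theta_0(\Phi F)=0$ for every $F\in\cA(\cX')$,
\item[(c)] every $\theta_0$-semistable constellation on $\cX$ is isomorphic to
$\Phi F$ for some $F\in\cA(\cX')$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:reduction}
Let $(\Phi,\theta_0)$ be a reduction of $\cX$ to $\cX'$, and $\theta'$ a
resolving parameter on $\cX'$. Then
\begin{enumerate}
\item there is a parameter $\theta_1$ on $\cX$ with $\theta_1\circ\Phi=\theta'$,
\item for any such $\theta_1$, the parameter $\theta=\theta_0+\epsilon\theta_1$
is resolving for all sufficiently small $\epsilon>0$.
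\end{enumerate}
\end{prop}
\begin{proof}
If $\theta'=\chi(E',-)$, then $\theta_1=\chi(\Phi E',-)$ satisfies (1) by (a).

Let $M$ be a $\theta$-semistable constellation. By
Lemma~\ref{lemma:basic}~(3), we can choose $\epsilon$ independently of $M$ so that
$M$ is $\theta_0$-semistable. Hence $M=\Phi F$ by (c). By (a) we have
$\End(F)=\bC$ and $\chi(E,F)=\chi(\Phi E,M)=\rank E$ for all $E\in K(\cX')$.
Thus $F$ is a constellation. The functor $\Phi$ is exact on $\cA(\cX')$, so for
$F'\subset F$ we have $\epsilon\theta'(F')=\theta(\Phi F')\geq0$.
Hence $F$ is $\theta'$-semistable.

It remains to see that $O_F^{\rm def}\simeq O_M^{\rm def}$ as $R$-algebras.
A deformation of $M$ over an Artin local algebra $C$ is an iterated extension
of copies of $M$, equipped with an action of $C$. By (a), it is the image of an
object of $\cA(\cX')$ with an action of $C$, which is unique up to isomorphism.
An exact faithful functor commutes with the tensor product by finite $C$-modules,
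so it preserves and reflects flatness over $C$. Hence $\Phi$ identifies the two
deformation functors, compatibly with the action of $R$. This proves (2).
\end{proof}

\subsection{Semistable modules over a tilting algebra}
The next lemma adapts the connectedness argument of \cite[\S~8]{BKR01}.

\begin{lemma}\label{lemma:point}
Let $\cY$ be a smooth separated three-dimensional Deligne--Mumford stack whose coarse
space is projective and birational over an affine variety.
Let $\cT=\bigoplus_i\cT_i$ be a vector bundle and $B=\End(\cT)^{\rm op}$.
Let $\theta$ be a linear form in the dimension vectors of finite-dimensional
$B$-modules. Assume that
\begin{enumerate}
\item[(i)] $\Phi_B=\bR\Hom(\cT,-):D(\cY)\to D^b(\op{mod}B)$ is an equivalence,
and the $\cT_i$ span $K(\cY)$,
\item[(ii)] for every simple $s\in\cA(\cY)$, we have $\theta(\Phi_Bs)=0$ and
$\Phi_Bs$ is $\theta$-stable.
\end{enumerate}
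Let $M$ be a $\theta$-semistable module of dimension vector $(n\rank\cT_i)_i$.
Then $M\simeq\Phi_BF$ for some $F\in\cA(\cY)$, and $\chi(E,F)=n\rank E$ for all
$E\in K(\cY)$.
\end{lemma}
\begin{proof}
Put $F=\Phi_B^{-1}M$. The functor $\Phi_B$ is linear over $H^0(O_\cY)$, so the
inverse image of a finite-dimensional module is supported on finitely many
fibers over the affine base. The formula for $\chi(E,F)$ holds for
$E=\cT_i$, hence for all $E$.

Let $P$ be a stable Jordan--H\"older factor of $M$ which is not of the form
$\Phi_Bs$, and put $F_P=\Phi_B^{-1}P$. By (ii), there are no non-zero
homomorphisms between $P$ and $\Phi_Bs$ in either direction. Hence
$\Ext^i(F_P,s)=0$ for $i\leq0$. Since $s\otimes\omega_\cY^{-1}$ is again simple,
Serre duality gives
$$\Ext^i(F_P,s)\simeq\Ext^{3-i}(s\otimes\omega_\cY^{-1},F_P)^\vee=0
\qquad(i\geq3).$$
Thus $F_P$ is locally a complex of two vector bundles in degrees $-2$ and $-1$,
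which is generically exact. It follows that $F_P=\cG_P[1]$ for a non-zero sheaf
$\cG_P$, whose support is complete and is a divisor.

Let $L$ be the pullback of an ample line bundle on the coarse space.
The fibers of $\cT$ contain all irreducible representations of the stabilizers,
because $\Phi_Bs\neq0$. Hence $\chi(\cT\otimes L^{-k},\cG_P)$ is a polynomial in $k$
of degree two with positive leading coefficient. On the other hand,
$\chi(\cT\otimes L^{-k},s)$ and $\chi(\cT\otimes L^{-k},F)$ are independent of $k$.
Summing over the factors of $M$, we see that no such $P$ exists.
Hence $F$ is an iterated extension of simple objects of $\cA(\cY)$.
\end{proof}

\section{Normal subgroups}\label{sec:normal}
For a normal subgroup $N$ of $G$, we define a parameter on $[U/G]$ by
$$\theta_N(M)=\dim M-|N|\dim M^N.$$
This is the leading term of the parameter for the iterated Hilbert scheme
in \cite{IIN13}. We use it for two choices of $N$.

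\subsection{The subgroup generated by pseudo-reflections}
Let $G_0\subset G$ be this subgroup. By the Chevalley--Shephard--Todd theorem,
$U'=U/G_0$ is an affine space and $S$ is free of rank $|G_0|$ over $S^{G_0}$.
The group $G'=G/G_0$ acts on $U'$ linearly in suitable coordinates and has no
pseudo-reflections. It acts freely over the smooth locus of $X=U'/G'$.
See \cite{Prill67}.

\begin{lemma}\label{lemma:reflection}
The pullback $\Phi=S\otimes_{S^{G_0}}-$ and $\theta_{G_0}$ form a reduction of
$[U/G]$ to $[U'/G']$.
\end{lemma}
\begin{proof}
The functor $\Phi$ is exact, and its right adjoint $(-)^{G_0}$ is exact and is a left
inverse of it. Moreover $\dim\Phi F=|G_0|\dim F$. This proves (a) and (b).
Let $M$ be a $\theta_{G_0}$-semistable constellation. The cokernel of
$\Phi(M^{G_0})\to M$ has no $G_0$-invariants, so it is zero by semistability.
Both sides have dimension $|G|$. This proves (c).
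\end{proof}

\subsection{The subgroup $G\cap\SL(3,\bC)$}
Let $N=G\cap\SL(3,\bC)$ and $W=N\Hilb(U)$. The cyclic group $\Gamma=G/N$ acts on $W$.
We recall the main result of \cite{BKR01}.

\begin{thm}\label{thm:BKR}
The scheme $W$ is a projective crepant resolution of $U/N$, and the integral
functor $\Phi_N:D(W)\to D([U/N])$ whose kernel is the structure sheaf of the universal
cluster is an equivalence.
\end{thm}

The universal cluster is $G$-invariant, so it also defines
$\Phi:D([W/\Gamma])\to D([U/G])$. This is an equivalence, because the adjunction
morphisms become those of $\Phi_N$ when we restrict to $N$. See also \cite{IU15}.

\begin{prop}\label{prop:SL}
The pair $(\Phi,\theta_N)$ is a reduction of $[U/G]$ to the diagonal orbifold
$[W/\Gamma]$.
\end{prop}
\begin{proof}
For $F\in\cA([W/\Gamma])$, the $N$-sheaf $\Phi F$ is an iterated extension of
$N$-clusters. Hence (a) and (b) hold.

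Let $M$ be a $\theta_N$-semistable constellation. Among the $N$-subsheaves of $M$ on
which $\theta_N$ is minimal there is a largest one, and it is $G$-invariant.
Hence $M$ is $\theta_N$-semistable as an $N$-sheaf. As a representation of $N$,
it is a multiple of $\bC[N]$.

We apply Lemma~\ref{lemma:point} to the dual $\cT$ of the tautological bundle of
$W$, for which $\Phi_B=\Phi_N$. The summands of $\cT$ correspond to the modules
$S\otimes\rho$, so they span $K(W)$. A proper $N$-subsheaf of an $N$-cluster has
no invariants, so that (ii) holds. Hence the complex on $W$ underlying $\Phi^{-1}M$
is a zero-dimensional sheaf. This proves (c).
\end{proof}

\section{Weighted blow-ups and special characters}\label{sec:blowup}
The goal of this section is Theorem~\ref{thm:blowup}.
Let $g\in G_x$ have order $m$, let $\zeta=e^{2\pi\sqrt{-1}/m}$, and let
$\zeta^{a_1},\zeta^{a_2},\zeta^{a_3}$ $(0\leq a_i<m)$ be the eigenvalues of $g$ on the
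cotangent space at $x$. We put
$$I=\{i;\ a_i>0\},\qquad\sigma=a_1+a_2+a_3,$$
and call $\sigma/m$ the \emph{age} of $g$ at $x$.

\subsection{The orbifold $\cX'$}
Let $\cX=[W/T]$ be diagonal, $1\neq g\in T$, and $Z$ the union of the
$T$-translates of a connected component of $W^g$. The $a_i$ are constant along
$Z$, because $T$ is commutative. We assume throughout this section that
$\sigma\leq m$.

The ideal of $Z$ is locally generated by $g$-eigenfunctions $x_i$ $(i\in I)$ with
eigenvalues $\zeta^{a_i}$. Give $x_i$ the weight $a_i$, and let $\cI_n$
$(n\in\bZ)$ be the ideal generated by the monomials of weight at least $n$.
An eigenfunction with eigenvalue $\zeta^k$, $0<k<m$, lies in $\cI_k$, since its
expansion along $Z$ involves only weights congruent to $k$ modulo $m$.
Hence the $\cI_n$ do not depend on the choice of the $x_i$. They define
$T$-invariant ideal sheaves on $W$, which are trivial outside $Z$.

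Let $\widehat W$ be the complement in $\Spec_W\bigoplus_{n\in\bZ}\cI_n$ of the zero
locus of $\bigoplus_{n>0}\cI_n$. The algebra is locally generated by
$u=1\in\cI_{-1}$ and $\xi_i=x_i\in\cI_{a_i}$, with relations $x_i=u^{a_i}\xi_i$.
Thus $\widehat W$ is smooth, and $T\times\bG_m$ acts on it.
Let $\gamma\in T\times\bG_m$ be the element which acts on $\cI_n$ as $\zeta^{-n}g$.
It fixes the $\xi_i$ and multiplies $u$ by $\zeta$. Hence $\langle\gamma\rangle$ acts
freely where $u\neq0$, and by pseudo-reflections along $u=0$. We put
$$\widehat\cX=[\widehat W/(T\times\bG_m)],\qquad
\cX'=\bigl[(\widehat W/\langle\gamma\rangle)\big/
((T\times\bG_m)/\langle\gamma\rangle)\bigr].$$
Then $\cX'$ is a diagonal orbifold. The morphism $\mu:\widehat\cX\to\cX$ is the
weighted blow-up, and $\nu:\widehat\cX\to\cX'$ is the $m$-th root stack along the
exceptional divisor. Both are isomorphisms away from $Z$. We define
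$$\Phi=\bR\mu_*\nu^*:D(\cX')\to D(\cX).$$

\begin{thm}\label{thm:blowup}
Under the above assumption,
\begin{enumerate}
\item there is a parameter $\theta_0$ such that $(\Phi,\theta_0)$ is a reduction of
$\cX$ to $\cX'$,
\item the stabilizer of a point of $\cX'$ over $x\in Z$ has order less than $|G_x|$.
\end{enumerate}
\end{thm}

The full faithfulness of $\Phi$ is a case of the results of \cite{Kawamata05}.
We include its proof, since we need the explicit form of $\Phi$. On torus-invariant
constellations, this form corresponds to the round down functions of
\cite{Jung16} and \cite{Jung18}.

\subsection{The linear model}\label{subsec:linear}
In this and the next subsection, we suppose $\cX=[\bA^3/H]$ for a finite diagonal
group $H\ni g$, and write $\cY$ for $\cX'$. Let $\chi_i\in H^\vee$ be the character of
the coordinate $x_i$, and let
$$\Lambda=\{(\chi,j)\in H^\vee\times\bZ;\ \chi(g)=\zeta^j\}.$$
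We call $j$ the \emph{level} of $(\chi,j)$, and denote by $\Lambda_n$ the set of
elements with $0\leq j<n$. We identify $\Lambda_m$ with $H^\vee$, and call the
characters in $\Lambda_\sigma\subset\Lambda_m$ \emph{special}.

Put $\tau=u^m$, and $\xi_i=x_i$ for $i\notin I$. The ring
$\widehat S=\bC[\xi_1,\xi_2,\xi_3,\tau]$ is $\Lambda$-graded by
$\deg\xi_i=(\chi_i,a_i)$ and $\deg\tau=(1,-m)$, and
$$\cY=\bigl[(\Spec\widehat S\setminus\{\xi_i=0\text{ for all }i\in I\})\big/
\Hom(\Lambda,\bG_m)\bigr].$$
Let $A=\bC[x_1,x_2,x_3]\#H$, with primitive idempotents $e_\lambda$
$(\lambda\in\Lambda_m)$. For $\lambda,\lambda'\in\Lambda_m$, we have
$e_{\lambda'}Ae_\lambda=\widehat S_{\lambda'-\lambda}$ by the substitution
$\xi_i\mapsto x_i$, $\tau\mapsto1$. Indeed, the exponent of $\tau$ which is needed to
give $\xi^\alpha$ the degree $\lambda'-\lambda$ is an integer greater than $-1$.
If $\lambda=(\chi,j)\in\Lambda_m$, then the direct image by $\nu$ of the line bundle
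of degree $(\chi,0)$ is $u^jO(\lambda)$. Hence
\begin{equation}\label{eq:Phi}
\Phi F=\bigoplus_{\lambda\in\Lambda_m}\bR\Gamma(\cY,F(\lambda))
\end{equation}
as a complex of $A$-modules. We put
$$e=\sum_{\lambda\in\Lambda_\sigma}e_\lambda,\qquad B=eAe,\qquad
\cT=\bigoplus_{\lambda\in\Lambda_\sigma}O(-\lambda).$$

\begin{lemma}\label{lemma:special}
The following hold.
\begin{enumerate}
\item $\Phi(O(-\lambda))=Ae_\lambda$ for $\lambda$ special.
\item $\cT$ satisfies the condition {\rm(i)} of Lemma~\ref{lemma:point}, with
$\Phi_B=e\Phi$.
\item $\Phi$ is fully faithful, and
$Ae\overset{\bL}{\otimes}_Be\Phi F\to\Phi F$ is an isomorphism for all $F\in D(\cY)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The local cohomology of $\widehat S$ along the ideal $(\xi_i;\ i\in I)$ is spanned
by monomials in which every $\xi_i$ $(i\in I)$ has a negative exponent.
These have level at most $-\sigma$. Hence
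$\bR\Gamma(O(\lambda))=\widehat S_\lambda$ if the level of $\lambda$ is greater than
$-\sigma$. This proves (1), and shows that $\bR\Hom(\cT,\cT)=B^{\rm op}$.

Every finite graded $\widehat S$-module has a finite free resolution, so the
$O(\lambda)$ generate $D(\cY)$ as a triangulated category. The Koszul complex of
$(\xi_i)_{i\in I}$ is exact on $\cY$. Its two ends are line bundles whose levels differ by
$\sigma$, and all its other terms have levels strictly between them.
Hence the summands of $\cT$ already generate $D(\cY)$, and span $K(\cY)$.
Thus $\cT$ is a tilting bundle on a smooth stack, and (2) follows from tilting
theory (see \cite{HV07}). Both assertions of (3) hold for the summands of $\cT$
by (1), hence in general.
\end{proof}

The part (1) is the counterpart of the computation for special full sheaves on
surfaces in \cite[\S~5.1]{IN16}. For the use of the functor $Ae\otimes_B-$ to compare
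moduli spaces, see \cite{CIK18}.

\subsection{The polynomials $p$ and $q$}
For a finite-dimensional $A$-module or $B$-module $M$, let $M_j$ be its part of
level $j$. For a real polynomial $\phi=\sum_j\phi_jt^j$ of degree less than $m$, we put
$$\theta_\phi(M)=\sum_j\phi_j\dim M_j.$$
Let $d=|I|$ and $[n]=(1-t^n)/(1-t)$. We define
$$p=-(1-t^{d-1})\prod_{i\in I}[a_i].$$
Then $\deg p<\sigma$, and for every $i\in I$ we have
\begin{equation}\label{eq:p}
p=(t^{a_i}-1)\,[d-1]\prod_{k\in I\setminus\{i\}}[a_k]
=(t^{a_i}-1)\sum_{0\leq j<\sigma-a_i}c_{ij}t^j,\qquad c_{ij}>0.
\end{equation}
If $d=1$, then $p=0$ and the sum is empty.
Let $q$ be the unique multiple of $\prod_{i\in I}(1-t^{a_i})$ of the form
$$q=\sum_{\sigma\leq j<m}t^j+(\text{terms of degree less than }\sigma).$$

\begin{lemma}\label{lemma:stable}
Let $s$ be a simple object of $\cA(\cY)$. Then
\begin{enumerate}
\item $\theta_p(\Phi s)=\theta_q(\Phi s)=0$,
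\item the $B$-module $e\Phi s$ is $\theta_p$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
The spaces $H^0(s(\lambda))$ $(\lambda\in\Lambda)$ have dimension at most one. Each of
$\xi_1,\xi_2,\xi_3,\tau$ acts on their sum either by zero or bijectively, and
$\xi_i$ is bijective for some $i\in I$. Hence $\dim(\Phi s)_j$ has period $a_i$ in the
range $0\leq j<m$. Since $p$ and $q$ are divisible by $1-t^{a_i}$, this proves (1).

Next we prove (2). If $\tau$ is bijective, then $s$ lies outside the exceptional
divisor. Then $\Phi s$ is a simple $A$-module, and $e\Phi s$ is a simple $B$-module.
So we suppose that $\tau$ acts by zero. Let $M'\subset e\Phi s$ be a submodule.
For every $i\in I$ such that $\xi_i$ is bijective, \eqref{eq:p} gives
$$\theta_p(M')=\sum_{0\leq j<\sigma-a_i}c_{ij}(\dim M'_{j+a_i}-\dim M'_j)\geq0.$$
Suppose that equality holds. Then the sum $M''$ of the weight spaces of $e\Phi s$ not
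contained in $M'$ is preserved by $\xi_i$ for all $i\in I$. It is also preserved by
$\xi_i$ for $i\notin I$, because such a $\xi_i$ is zero or is an automorphism of each
level which preserves $M'$. Since $B$ acts through monomials in the $\xi_i$, we obtain
$e\Phi s=M'\oplus M''$ as $B$-modules. But $\End(e\Phi s)=\bC$ by
Lemma~\ref{lemma:special}~(2). Hence $M'=0$ or $M''=0$. This proves (2).
\end{proof}

\begin{prop}\label{prop:linear}
Let $\phi=p+\epsilon q$, where $\epsilon>0$ is sufficiently small in terms of $q$ and $|H|$.
Then every $\theta_\phi$-semistable $H$-constellation $M$ is isomorphic to $\Phi F$ for
some $F\in\cA(\cY)$.
\end{prop}
\begin{proof}
Since $\theta_p$ takes integer values and $\epsilon$ is small, $M$ is
$\theta_p$-semistable. For a $B$-submodule $M'\subset eM$ we have $eAM'=M'$, so that
$\theta_p(M')=\theta_p(AM')\geq0$. Thus $eM$ is $\theta_p$-semistable.
By Lemmas~\ref{lemma:point}, \ref{lemma:special} and \ref{lemma:stable}, we have
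$eM\simeq e\Phi F$ for some $F\in\cA(\cY)$ with $\dim H^0(F(\lambda))=1$ for all
$\lambda\in\Lambda$. In particular $\dim\Phi F=|H|$ by \eqref{eq:Phi}.

The quotient $M/AeM$ contains only non-special characters, on each of which
$\theta_\phi$ has the value $\epsilon>0$. Hence it is zero, that is, $M$ is generated by its
special part. By Lemma~\ref{lemma:special}~(3), we obtain a surjection
$$\Phi F\simeq Ae\otimes_BeM\to M.$$
It is an isomorphism, because the dimensions are equal.
\end{proof}

\subsection{The parameter $\theta_0$}
\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $x\in Z$ and $H=G_x$. \'Etale locally on its coarse space, $\cX$ is isomorphic near
$x$ to the linear quotient $[\bA^3/H]$. The ideals $\cI_n$ are determined by $g$, so
$\cX'$ and $\Phi$ correspond to those of Subsection~\ref{subsec:linear}.

A point of $\cY$ with $\xi_i\neq0$, $i\in I$, has a stabilizer of order at most
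$$|\Lambda/\bZ\deg\xi_i|=a_i|H|/m<|H|.$$
This proves (2).

Full faithfulness of $\Phi$ can be tested \'etale locally on the coarse space, on the
pullback of the generator $\cT$. Hence it follows from Lemma~\ref{lemma:special}.
The rest of Definition~\ref{defn:reduction}~(a) is clear.

Since $|G_x|$ is bounded, we can choose one $\phi=p+\epsilon q$ such that
Proposition~\ref{prop:linear} holds for all $x\in Z$. We claim that there is a parameter
$\theta_0$ on $\cX$ such that, for $M$ supported at $x$,
\begin{equation}\label{eq:theta0}
\theta_0(M)=\begin{cases}\theta_\phi(M)/|G_x|&(x\in Z),\\0&(x\notin Z).\end{cases}
\end{equation}
For $x\in Z$ we have
$$\theta_\phi(M)=\frac1m\sum_{k=0}^{m-1}\phi(\zeta^{-k})\tr(g^k|M),\qquad
\tr\bigl(g^{-k}|[O_Z]_x\bigr)=\prod_{i\in I}(1-\zeta^{-ka_i})=:b_k.$$
If $b_k=0$, then $\phi(\zeta^{-k})=0$, because $\phi$ is divisible by every
$1-t^{a_i}$ $(i\in I)$. Only finitely many elements of $T$ have fixed points. Hence there is a
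complex linear combination $\beta$ of characters of $T$ such that
$\beta(g^{-k})=\phi(\zeta^{-k})/(mb_k)$ whenever $b_k\neq0$, and $\beta(h)=0$ for all other
$h$ with $W^h\neq\emptyset$. By \eqref{eq:euler}, the class $E=\beta\cdot[O_Z]$ of rank zero gives
the values \eqref{eq:theta0}. These values are real, so we may replace $E$ by its real part.
This proves the claim.

Now (b) follows from Lemma~\ref{lemma:stable}~(1). The condition (c) follows from
Lemma~\ref{lemma:basic}~(2) and Proposition~\ref{prop:linear} at the points of $Z$, and it is
trivial at the other points. This proves (1).
\end{proof}

\section{Terminal quotient singularities}\label{sec:terminal}
In this section $G$ is of type $\frac1r(1,a,b)$, where $r=a+b$ and $a,b$ are coprime
positive integers. We denote the coordinates by $x,y,z$.
The weighted blow-up of $X$ with weights $\frac1r(1,a,b)$ has three charts. The first is $\bA^3$,
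the second is of type $\frac1a(1,b,-b)$, and their (orbifold) coordinates are
\begin{equation}\label{eq:charts}
(x^r,\ y/x^a,\ z/x^b),\qquad(x/y^{1/a},\ z/y^{b/a},\ y^{r/a}).
\end{equation}
The third is obtained from the second by exchanging $(y,a)$ and $(z,b)$.
Repeating the blow-up in the last two charts gives the \emph{economic resolution}.
See \cite{Reid87} and \cite{Jung16}. Here the age is $1+1/r$, so
Section~\ref{sec:blowup} does not apply.

\subsection{The McKay quiver and weak relations}
The McKay quiver has the vertices $j\in\bZ/r$, which we represent by $0\leq j<r$, and the arrows
$$x_j:j\to j+1,\qquad y_j:j\to j+a,\qquad z_j:j+a\to j.$$
A $G$-constellation with a basis of eigenvectors is a point of the subscheme $\Rep(r,a)$ of $\bA^{3r}$
defined by
\begin{align*}
&({\rm I}_j)\quad x_jy_{j+1}=y_jx_{j+a},\qquad
({\rm II}_j)\quad z_jx_j=x_{j+a}z_{j+1}\qquad(j\in\bZ/r),\\
&({\rm III})\quad y_jz_j\text{ is independent of }j.
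\end{align*}
This makes sense for $r=1$ as well. A relation is lost when we pass to a chart, so we run
the induction on a larger scheme.

\begin{defn}
Let $\Rep^w(r,a)\supset\Rep(r,a)$ be the scheme defined by all the above relations
except $({\rm I}_{r-1})$ and $({\rm II}_{r-1})$.
\end{defn}

\begin{rem}\label{rem:symmetry}
Exchanging $y$ and $z$ identifies $\Rep(r,b)$ with $\Rep(r,a)$. It identifies $\Rep^w(r,b)$ with
the scheme defined by all the relations of $\Rep(r,a)$ except $({\rm I}_{b-1})$ and $({\rm II}_{b-1})$.
\end{rem}

We identify a subquotient of a representation with its set of vertices.
An \emph{arc} is a non-empty proper subset $\{v,v+a,v+2a,\dots,v'\}$ of $\bZ/r$. We put
$$w_j=\begin{cases}1&(0\leq j<b),\\0&(b\leq j<r),\end{cases}\qquad
\psi_j=w_{j-a}-w_j=\begin{cases}-1&(j<\min(a,b)),\\1&(j\geq\max(a,b)),\\0&(\text{otherwise}).\end{cases}$$
The parameter $\psi$ is symmetric in $a$ and $b$, and it satisfies
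\begin{gather}
\psi(\{v,v+a,\dots,v'\})=w_{v-a}-w_{v'},\label{eq:arc}\\
\psi_{j+1}-\psi_j=\delta_{j,a-1}+\delta_{j,b-1}-2\delta_{j,r-1},\label{eq:diff}\\
\psi(\{0,1,\dots,k\})<0\qquad(0\leq k\leq r-2).\label{eq:initial}
\end{gather}

\begin{defn}\label{defn:admissible}
For $r=1$, the parameter $0$ is \emph{admissible}. For $r\geq2$, let $\theta'$ and $\theta''$ be
admissible for $(a,b\bmod a)$ and $(b,a\bmod b)$ respectively. Let $\eta=(\eta_j)_{0\leq j<r}$ be a
rational vector whose sums over the residue classes modulo $a$ give $\theta'$, and whose sums
over the residue classes modulo $b$ give $\theta''$. Then
$$\theta=\eta+\kappa\psi,\qquad\kappa\in\bZ,\quad\kappa>\textstyle\sum_j|\eta_j|,$$
is \emph{admissible} for $(r,a)$.
\end{defn}

Such an $\eta$ exists by the Chinese remainder theorem, because $1-t^a$ and $1-t^b$ have
greatest common divisor $1-t$, and their least common multiple has degree $r-1$.
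If $\psi(P)\neq0$ for a subset $P$, then $\theta(P)$ has the same sign as $\psi(P)$.
In particular, $\theta$-semistable representations are $\psi$-semistable.

\subsection{$\psi$-semistable representations}
Let $M$ be a $\psi$-semistable closed point of $\Rep^w(r,a)$, and $P$ a $\psi$-stable
Jordan--H\"older factor of $M$. It satisfies the same relations as $M$.
In the next lemma, all arrows are those of $P$. We put
$$J=\{j;\ x_j\neq0\},\qquad K=P\setminus J,\qquad Q=P\setminus(J+1).$$
Thus $K$ and $Q$ are the kernel and the cokernel of $x$ as vector spaces.

\begin{lemma}\label{lemma:factor}
Suppose that $x$ is non-zero and nilpotent on $P$. Then
\begin{enumerate}
\item $a-1\in J$, $b-1\in J$, $r-1\notin J$, and $\psi(J+1)=1$,
\item no non-zero arrow goes from $J+1$ to $Q$, except possibly $z_0:a\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varepsilon_j=1$ for $j\in J$ and $\varepsilon_j=0$ otherwise. By \eqref{eq:diff},
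\begin{equation}\label{eq:KQ}
\psi(K)-\psi(Q)=\psi(J+1)-\psi(J)=\varepsilon_{a-1}+\varepsilon_{b-1}-2\varepsilon_{r-1}.
\end{equation}
Put $\varepsilon=(\varepsilon_{r-1},\varepsilon_{a-1})$. We claim that
\begin{equation}\label{eq:bounds}
\min\{\psi(K),-\psi(Q)\}\geq
\begin{cases}0&\text{if }\varepsilon=(1,0),\\1&\text{otherwise}.\end{cases}
\end{equation}

First we consider $K$. If no non-zero arrow leaves $K$, then $K$ is a non-zero proper
subrepresentation, and $\psi(K)\geq1$. A non-zero arrow $y_j$ (resp.\ $z_j$) from $K$ to $J$
violates $({\rm I}_j)$ (resp.\ $({\rm II}_j)$). Hence there is at most one such arrow $\alpha$, and
$$\alpha=y_{r-1},\ \varepsilon=(0,1)\qquad\text{or}\qquad\alpha=z_{r-1},\ \varepsilon=(1,0).$$
In the first case, $x_jy_{j+1}\neq0$ implies $y_jx_{j+a}\neq0$ for all $j$, because $x_{r-1}=0$.
In the second case, $x_{j+a}z_{j+1}\neq0$ implies $z_jx_j\neq0$ for all $j$, because $x_{a-1}=0$.
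In both cases, therefore, the height $h(v)=\max\{k;\ v\in x^kP\}$ does not decrease along
non-zero arrows with the same letter as $\alpha$.

Let $K''$ be the set of vertices from which the tail of $\alpha$ can be reached by a non-zero
path in $K$, including the tail itself. The head of $\alpha$ is not in $K$. Hence $K''$ is an arc with
the tail of $\alpha$ at one end, and each of its vertices is joined to that end by arrows with the
same letter as $\alpha$. So $h\leq h(\text{head of }\alpha)$ on $K''$. Following $x$ from the head of
$\alpha$, we reach a vertex of $K$ of greater height. Hence $K'=K\setminus K''$ is non-empty.
It is a proper subrepresentation, so that $\psi(K')\geq1$. By \eqref{eq:arc} and $w_{r-1}=0$, we have
$\psi(K'')\geq0$ in the first case, and $\psi(K'')\geq-1$ in the second case.
This proves \eqref{eq:bounds} for $K$.

The argument for $Q$ is dual. If no non-zero arrow enters $Q$, then $\psi(Q)\leq-1$.
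Otherwise there is exactly one such arrow $\alpha$, and
\begin{equation}\label{eq:enter}
\alpha=z_0,\ \varepsilon=(0,1)\qquad\text{or}\qquad\alpha=y_0,\ \varepsilon=(1,0).
\end{equation}
The function $\max\{k;\ x^kv\neq0\}$ does not increase along non-zero arrows with the same
letter as $\alpha$. Let $Q''$ be the arc of vertices which can be reached in $Q$ from the head of $\alpha$.
Following $x$ backwards from the tail of $\alpha$, we reach a vertex of $Q\setminus Q''$.
Thus $Q\setminus Q''$ is a non-zero proper quotient, and $\psi(Q\setminus Q'')\leq-1$.
By \eqref{eq:arc} and $w_0=1$, we have $\psi(Q'')\leq0$ in the first case, and $\psi(Q'')\leq1$ in
the second case. This proves \eqref{eq:bounds}.

If $\varepsilon=(1,0)$, then the right-hand side of \eqref{eq:KQ} is negative, which contradicts
\eqref{eq:bounds}. Hence $\psi(K)-\psi(Q)\geq2$. This forces
$\varepsilon_{a-1}=\varepsilon_{b-1}=1$, $\varepsilon_{r-1}=0$ and $\psi(Q)=-1$, which proves (1).
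The part (2) follows from \eqref{eq:enter}.
\end{proof}

\begin{prop}\label{prop:three}
Every $\psi$-semistable closed point $M$ of $\Rep^w(r,a)$ satisfies at least one of
$$x_0x_1\cdots x_{r-2}\neq0,\qquad y_0y_1\cdots y_{b-1}\neq0,\qquad z_bz_{b+1}\cdots z_{r-1}\neq0.$$
\end{prop}
\begin{proof}
We may replace $M$ by the direct sum of its stable factors, since this only replaces some arrows by zero.

Suppose first that $x=0$ on $M$. If $y_i=0$ with $0\leq i<b$ and $z_j=0$ with $b\leq j<r$, then the arc
$\{j+a,j+2a,\dots,i\}$ is a subrepresentation. On it $\psi=w_j-w_i=-1$, which is a contradiction.
Hence the second or the third condition holds.

Suppose next that $x\neq0$ on a factor $P$. If $x$ is not nilpotent on $M$, then all $x_j$ are non-zero.
So we may apply Lemma~\ref{lemma:factor}. Every factor on which $x\neq0$ contains $a-1$, so $x$ vanishes on
all factors other than $P$. Moreover $a,b\in J+1\subset P$.

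The vertices joined to $0$ by a $y$-arrow or a $z$-arrow are $a$ and $b$. If $0$ were in a factor
other than $P$, then $\{0\}$ would be a subrepresentation, contrary to $\psi_0=-1$.
Hence $0\in P$, and $0\notin J+1$. By Lemma~\ref{lemma:factor}, $(J+1)\cup\{0\}$ is a subrepresentation of
$P$ on which $\psi=1-1=0$. Hence it is equal to $P$, that is, $Q=\{0\}$. It follows that
$P=\{0,1,\dots,k\}$ with $x_0\cdots x_{k-1}\neq0$. By \eqref{eq:initial} we have $k=r-1$.
\end{proof}

\subsection{The three charts}
The following contains Theorem~\ref{thm:jung}.

\begin{thm}\label{thm:terminal}
Let $\theta$ be admissible for $(r,a)$. Then
\begin{enumerate}
\item the $\theta$-semistable open subschemes of $\Rep^w(r,a)$ and of $\Rep(r,a)$ coincide, and all
their points are $\theta$-stable,
\item $\cM_\theta$ is the economic resolution of $X$.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $r$. If $r=1$, then both schemes are $\bA^3$. Let $r\geq2$.
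The semistable locus is covered by the three open sets of Proposition~\ref{prop:three}.
By Remark~\ref{rem:symmetry}, it suffices to treat the first two, provided that we allow the
omitted pair $({\rm I}_j)$, $({\rm II}_j)$ to be the one with $j=r-1$ or the one with $j=b-1$.
The computations below are valid over any $\bC$-algebra.

\emph{The first open set.} After a change of basis, $x_0=\dots=x_{r-2}=1$.
The relations with $j\neq b-1,r-1$ say that $y_j$ and $z_j$ are constant for $0\leq j<b$, and
also for $b\leq j<r$. Each of the two remaining pairs says
$$y_b=x_{r-1}y_0,\qquad z_0=x_{r-1}z_b,$$
and (III) follows. Hence all relations hold, and the quotient is $\bA^3$ with coordinates
$x_{r-1},y_0,z_b$. All its points are stable by \eqref{eq:initial}.

\emph{The second open set.} The arrows $y_0,\dots,y_{b-1}$ join the vertices into $a$ chains, which are
the residue classes modulo $a$ in $\{0,\dots,r-1\}$. After a change of basis, $y_0=\dots=y_{b-1}=1$.
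The remaining changes of basis are those which are constant on the chains. We put
$$x'_i=x_i,\qquad y'_i=z_{b+i},\qquad z'_i=y_{b+i}\qquad(0\leq i<a),$$
and read the indices of $x',y',z'$ modulo $a$. This is a representation $M'$ of the McKay quiver for
$(a,b\bmod a)$. For $0\leq i\leq a-2$, the relations $({\rm II}_{b+i})$ and $({\rm I}_{b+i})$ of $M$ become
$({\rm I}_i)$ and $({\rm II}_i)$ of $M'$, in view of
\begin{equation}\label{eq:recover1}
x_j=x'_j\quad(0\leq j\leq r-2),\qquad z_j=y'_0z'_0\quad(0\leq j<b).
\end{equation}
Here the first equalities are equivalent to $({\rm I}_j)$ for $0\leq j\leq b-2$. The second ones, together
with (III) for $M'$, are equivalent to (III) for $M$. Thus $M'$ is a point of $\Rep^w(a,b\bmod a)$.
The relations $({\rm I}_{b-1})$ and $({\rm I}_{r-1})$, of which at least one is imposed, read
\begin{equation}\label{eq:recover2}
x_{r-1}=x'_{b-1}z'_0,\qquad x_{r-1}=z'_{a-1}x'_{a-1}.
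\end{equation}
Hence $M$ is determined by $M'$.

By \eqref{eq:recover1} and \eqref{eq:recover2}, every subrepresentation of $M'$ gives a
subrepresentation of $M$, which is a union of chains. Since $\psi$ vanishes on each chain, $\theta$
induces $\theta'$ on these unions. Hence $M'$ is $\theta'$-semistable if $M$ is $\theta$-semistable.
By the induction hypothesis, $M'$ then satisfies all the relations and is $\theta'$-stable.

Conversely, let $M'$ satisfy all the relations. The two expressions in \eqref{eq:recover2} agree by
$({\rm II}_{a-1})$ for $M'$. So \eqref{eq:recover1} and \eqref{eq:recover2} define $M$, and the only relations
still to be checked are $({\rm II}_j)$ for $0\leq j\leq b-1$ and for $j=r-1$. For $j\leq b-2$ they are clear.
For $j=b-1$ (resp.\ $j=r-1$), they follow from (III) and the first (resp.\ second) equality in
\eqref{eq:recover2}. Hence $M$ lies in $\Rep(r,a)$.

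Suppose moreover that $M'$ is $\theta'$-stable. A subrepresentation of $M$ meets each chain in a final segment.
By \eqref{eq:arc}, $\psi$ is positive on it unless it is a union of chains, and in that case it comes from a
subrepresentation of $M'$. Hence $M$ is $\theta$-stable. This proves (1).

We have also shown that $\cM_\theta$ is covered by three open sets, isomorphic to $\bA^3$, $\cM_{\theta'}$ and
$\cM_{\theta''}$. A free orbit in $(\bC^\times)^3$ is given by $x_j=x$, $y_j=y$, $z_j=z$, and lies in all three.
The changes of basis above turn $(x_{r-1},y_0,z_b)$ and $(x'_i,y'_i,z'_i)$ into the coordinates
\eqref{eq:charts}. By induction, $\cM_\theta$ is the toric variety with the fan of the economic resolution.
This proves (2).
\end{proof}

\section{The resolution $\cM_\theta$}\label{sec:proof}

\subsection{Terminal orbifolds}
We call a diagonal orbifold \emph{terminal} if every non-trivial element of every stabilizer has age
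greater than one.

\begin{lemma}\label{lemma:termination}
Every diagonal orbifold is carried to a terminal one by finitely many of the reductions in
Theorem~\ref{thm:blowup}.
\end{lemma}
\begin{proof}
Call a point $x$ bad if $G_x$ contains a non-trivial element of age at most one. Let $n$ be the largest
order of the stabilizer of a bad point, and $\Sigma$ the set of bad points with $|G_x|=n$.
Let $x\in\Sigma$ and $H=G_x$. All points of the connected component of $W^H$ through $x$ are bad,
so their stabilizers are equal to $H$ by the maximality of $n$. Hence the image of $\Sigma$ in $\cX$ has
finitely many connected components, and the stabilizer is constant on each of them.

Choose $1\neq g\in H$ of age at most one at $x$, and apply Theorem~\ref{thm:blowup} with $Z\ni x$.
All points of $Z$ are bad, so all stabilizers of $\cX'$ over $Z$ have order less than $n$.
A component of $\Sigma$ which meets $Z$ is contained in $Z$, and nothing changes outside $Z$.
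Hence either $n$ decreases, or $n$ is unchanged and the number of components decreases.
\end{proof}

\begin{lemma}\label{lemma:last}
A terminal orbifold $\cX$ has a resolving parameter.
\end{lemma}
\begin{proof}
If $1\neq h\in G_x$ had the eigenvalue $1$, then the ages of $h$ and $h^{-1}$ would have sum at most two.
Hence $G_x$ acts freely outside the origin of the tangent space. It follows that $G_x$ is cyclic, and that
it is trivial for all but finitely many $x$. By the terminal lemma (\cite{MS84}, \cite{Reid87}), each non-trivial
$G_x$ is of type $\frac1r(1,a,r-a)$ with $\gcd(r,a)=1$. Choose an admissible parameter $\theta_x$ for it.

The derived fiber at $x$ of the simple sheaf $O_x\otimes\rho$ has the character $\rho(h)\det(1-h)$, and
$\det(1-h)\neq0$ for $h\neq1$. By \eqref{eq:euler}, a real linear combination of such sheaves defines a
parameter $\theta$ on $\cX$ which restricts to $\theta_x$ at every $x$ with $G_x\neq1$.

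Let $F$ be a $\theta$-semistable constellation at $x$. By Lemma~\ref{lemma:basic}~(2) and
Theorem~\ref{thm:terminal}, it is a point of the economic resolution $Y$ of $\bA^3/G_x$, and
$O_F^{\rm def}=\widehat O_{Y,F}$ is regular of dimension three. Here $Y=\bA^3$ if $G_x=1$.
The homomorphism from $R$ factors as
$$R\to\widehat O:=\bC[[x_1,x_2,x_3]]^{G_x}\to\widehat O_{Y,F}.$$
The first map is injective, because $\cX\to X$ is birational. The second is injective, because the flat base
change of $Y$ to $\Spec\widehat O$ is integral and birational over $\Spec\widehat O$.
\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Lemma~\ref{lemma:reflection} to $G$, then Proposition~\ref{prop:SL} to $G'$, and then
Lemma~\ref{lemma:termination}. This gives a finite sequence of reductions from $[U/G]$ to a terminal orbifold.
By Lemma~\ref{lemma:last} and Proposition~\ref{prop:reduction}, $[U/G]$ has a resolving parameter.
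By Lemma~\ref{lemma:resolving}, a generic rational $\theta$ close to it gives a smooth irreducible $\cM_\theta$
with a projective birational morphism $f:\cM_\theta\to X$.

By construction, $\theta$ is close to $\theta_{G_0}$. By Lemma~\ref{lemma:reflection}, every point of
$\cM_\theta$ is therefore the pullback of a $G'$-constellation on $U'$. Over a smooth point of $X$ there is only
one $G'$-constellation, since the orbit is free. Hence $f$ is bijective over the smooth locus, and it is an
isomorphism there by Zariski's main theorem.
\end{proof}

\begin{rem}
We do not determine which resolutions of $X$ are of the form $\cM_\theta$. In particular, we do not settle
the conjecture of \cite{Jung18} on minimal models. We also note that Theorem~\ref{thm:jung} is proved for
the parameters of Definition~\ref{defn:admissible}, where $\kappa$ is large at each stage, and not for all
parameters in the cone described in \cite{Ked14}.
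\end{rem}

\section{Examples}
For a cyclic group of type $\frac1r(1,a_2,a_3)$, we denote by $\rho_j$ the character of $x_1^j$.

\subsection{The cyclic group $\frac1{14}(1,9,11)$}
For this group $G\Hilb(U)$ is reducible by \cite{CMT07}. We have $G=N\times\{\pm1\}$, where $N$ is of type
$\frac17(1,2,4)$. The toric variety $W=N\Hilb(U)$ is covered by seven copies of $\bA^3$, on each of which
$\Gamma=\{\pm1\}$ acts with determinant $-1$. It does not act by a reflection, because $G$ has no non-trivial
element of age less than one. Hence $[W/\Gamma]$ is terminal, with seven points of type $\frac12(1,1,1)$.

The parameter $\theta_1$ with $\theta_1(\rho_0)=-1$, $\theta_1(\rho_7)=1$ and all other values zero induces the
admissible parameter $(-1,1)$ at each of these points. Hence
$$\theta(\rho_0)=-6-\epsilon,\qquad\theta(\rho_7)=-6+\epsilon,\qquad\theta(\rho_j)=1\quad(j\neq0,7)$$
is resolving for small $\epsilon>0$. This is the parameter of the iterated Hilbert scheme of \cite{IIN13}.

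\subsection{The cyclic group $\frac17(1,2,3)$}
The orbifold $[U/G]$ is diagonal, and we apply Theorem~\ref{thm:blowup} to the generator, for which $m=7$ and
$\sigma=6$. The only non-special character is $\rho_6$. The coefficients of $p$ and $q$ are
$$p=(-1,-2,-1,1,2,1,0),\qquad q=(-1,1,1,0,-1,-1,1).$$
The orbifold $\cX'$ is terminal. It has one point of type $\frac12(1,1,1)$ and one of type $\frac13(1,2,2)$.
By \eqref{eq:Phi}, the simple sheaves at these points are sent to modules whose characters form a residue class
in $\{0,\dots,6\}$ modulo $2$ and modulo $3$ respectively.

The parameter $(-1,1)$ is admissible for $\frac12(1,1,1)$, and $(-4,1,3)$ is admissible for $\frac13(1,1,2)$.
The latter becomes $(-4,3,1)$ for $\frac13(1,2,2)$ after changing the generator. Both are induced by
$$\theta_1=(-2,3,1,-2,0,0,0).$$
Hence $\theta_p+\epsilon\theta_q+\epsilon'\theta_1$ is resolving for $0<\epsilon'\ll\epsilon\ll1$.

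\end{document}
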